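# Honeycomb theorems for cells of unequal areas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nobili, Novaga and Paolini found the least perimeter of a periodic tiling of the plane with two cells per period. We remove the restriction on the number of cells, and periodicity itself, in two explicit ranges. If all areas lie within a factor 1.9, it is asymptotically optimal to sort the cells into separate regular honeycombs. If there are two areas with ratio at least 4000, and at most two small cells per large cell, the optimum mixes a plain honeycomb with a honeycomb carrying a Reuleaux triangle at every vertex. We also compute the two-cell profile of every fixed lattice.

## 1. Introduction

Put
$$h=12^{1/4}=1.8612097\ldots,\quad m_1=\sqrt{2(\pi-\sqrt3)},\quad m_2=2\sqrt{\pi/3+1-\sqrt3},\quad \sigma=1/\sqrt3 .$$
Let $E_1,\dots,E_N\subset\mathbb R^2$ be essentially disjoint sets of finite positive area and finite perimeter $P(E_k)$. These *cells* need not be connected.

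Viewed as a *cluster*, they have perimeter $\operatorname{Per}=\frac12\sum P(E_k)+\frac12P(\bigcup E_k)$. If their translates under a lattice partition the plane, they generate a *periodic tiling*, with perimeter $\operatorname{Per}=\frac12\sum P(E_k)$.

### Previous results

Nobili, Novaga and Paolini [NNP] treated two cells per period, with areas $x\le\frac12$ and $1-x$. For each lattice $G$ they showed that a minimizer has type $(3;9)$, $(4;8)$ or $(6;6)$, according to the numbers of sides of its cells. Writing $\mathcal I_G(x)$ for the least perimeter, they proved
$$\inf_G\mathcal I_G(x)=\min\{h+m_1\sqrt x,\ 2+m_2\sqrt x,\ 2\sqrt[4]3\}.$$
They asked whether the type $(4;8)$ is absent for some lattice, and asked for a formula for $\mathcal I_G$ (Problems 4.1 and 4.2). They also posed the *Kelvin problem with unequal cells* (§4.3), where the number of cells is unrestricted, and asked whether their tilings are local minimizers. Their sequel [NNP2] concerns the $\ell_1$-perimeter.

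For arbitrarily many cells, Hales [H] proved $\operatorname{Per}\ge h\sum|E_k|$ when all $|E_k|\le1$. This is sharp when all the areas equal 1. The stability theorems of [CM] and [NN] allow almost equal areas, but they fix the number of cells and give no explicit range. For convex cells one can use L. Fejes Tóth's classical polygonal method [FT]. In the physics literature, $h\sum\sqrt{|E_k|}$ was proposed as an estimate of the minimum [GJJF], and candidates with two areas were compared in [FoT, TGF]. I know of no earlier sharp bound for arbitrarily many cells of unequal areas and unrestricted shape.

### New results

**Theorem 1.** *A cluster or periodic tiling with $\max|E_k|\le1.9\min|E_k|$ satisfies*
$$\operatorname{Per}\ge h\sum_k\sqrt{|E_k|}.$$
*Among periodic tilings, equality holds only for the regular honeycomb.*

The constant 1.9 cannot be replaced by 5, as the $(4;8)$ tiling with $x=1/6$ shows.

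For $0<\lambda\le1/3$, take the regular honeycomb with cells of area $1+2\lambda$ and replace every vertex by a Reuleaux triangle of area $\lambda$. Call the result $\mathbf H_\lambda$. Each period has one cell of area 1 and two of area $\lambda$. Its perimeter is $h+2\mu(\lambda)$, where
$$\mu(\lambda)=m_1\sqrt\lambda+\tfrac h2\big(\sqrt{1+2\lambda}-1\big).$$

**Theorem 2.** *Let $0<\lambda\le1/4000$. A cluster or periodic tiling with $N_1$ cells of area 1 and $N_2$ cells of area $\lambda$ satisfies*
$$\operatorname{Per}\ge hN_1+\mu(\lambda)N_2 .$$
*Among periodic tilings, equality holds only for the unit-area regular honeycomb and for $\mathbf H_\lambda$.*

Theorem 1 is asymptotically sharp for every admissible list of areas repeated many times. Theorem 2 is asymptotically sharp whenever $N_2\le2N_1$.

Let $\mathcal K(x)$ be the infimum of $\operatorname{Per}/k$ over all $k$ and all periodic tilings with $k$ cells of area $x$ and $k$ cells of area $1-x$. The profile of [NNP] is the case $k=1$. As in [NNP, Definition 4.3], a tiling is a *local minimizer* if no compactly supported change that preserves all areas reduces its length.

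**Corollary 3.**

*(a) We have*
$$\mathcal K(x)=\begin{cases}m_1\sqrt x+\frac h2\big(\sqrt{1-x}+\sqrt{1+x}\big),&0<x\le\frac1{4001},\\[2pt] h\big(\sqrt x+\sqrt{1-x}\big),&\frac{10}{29}\le x\le\frac12.\end{cases}$$
*In these ranges no periodic tiling attains the infimum, unless $x=\frac12$.*

*(b) For $\lambda\le1/4000$, the tiling $\mathbf H_\lambda$ is a local minimizer.*

*(c) None of the $(3;9)$ tilings attaining $\inf_G\mathcal I_G(x)$ is a local minimizer.*

For the last result, let $G$ have covolume 1. Choose a reduced basis $u,v$, so that $p=|u|\le q=|v|$ and $0\le b=u\cdot v\le p^2/2$. Define
$$M(\beta)=\sqrt{p^2+q^2+2b\cos\beta+2\sin\beta},\qquad \rho(\beta)=\sin\beta+\tfrac\pi3-\sqrt3,$$
$$F_3(x)=M(\tfrac{2\pi}3)+m_1\sqrt x,\qquad F_4(x)=\max_{\pi/3\le\beta\le\pi/2}\Big(M(\beta)+2\sqrt{x\rho(\beta)}\Big),\qquad F_6=\sqrt{3p^2+q^2+2\sqrt3}.$$

**Theorem 4.** *For every $G$ and $0<x\le\frac12$,*
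$$\mathcal I_G(x)=\min\{F_3(x),F_4(x),F_6\}.$$
*The equations $F_3=F_4$ and $F_4=F_6$ have unique solutions $x_1$ and $x_2$, and $0<x_1<x_2<\frac12$. Minimizers have type $(3;9)$ for $x<x_1$, type $(4;8)$ for $x_1<x<x_2$, and type $(6;6)$ for $x>x_2$.*

This settles Problems 4.1 and 4.2 of [NNP]. The value of $\mathcal K$ between the two ranges of Corollary 3 remains open, as does local minimality of the $(4;8)$ tilings.

### Method

Like Hales, we divide each edge's length between its two faces, bound each face's share, and sum using Euler's formula. We also borrow his deletion of tiny faces. The new ingredient is a scale-invariant division of length. Combined with Steiner's device of gluing circular caps onto a polygon, it reduces the face estimates to inequalities in one variable. Hales's theorem is not used.

All decimal constants are evaluations of closed-form expressions and can be checked with a calculator.

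## 2. A scale-invariant hexagonal inequality

Curves are piecewise smooth and may self-intersect. A closed curve of signed area $A\ge0$ has length at least $2\sqrt{\pi A}$, with equality only for a circle traversed once.

For an oriented arc $e$, let $\ell$ be its length and $c$ the length of its chord. Let $X$ be the signed area of $e$ closed up by the chord, and let $\bar e$ be the reversed arc.

Let $D(t)$ be the length of the circular arc with chord 1 and signed area $t$. Dido's inequality gives $|X|\le\ell^2/(2\pi)$. For $c>0$ it also gives $\ell\ge cD(X/c^2)$, with equality only for circular arcs and segments.

The function $D$ is even. In terms of the half-angle $\theta\in[0,\pi)$ of the arc,
$$t=\tau(\theta):=\frac{\theta-\sin\theta\cos\theta}{4\sin^2\theta},\qquad D=\frac\theta{\sin\theta},\qquad D'=2\sin\theta,\qquad D''=\frac{2\cos\theta}{\tau'(\theta)}.$$
Here $\tau'=(\sin\theta-\theta\cos\theta)/(2\sin^3\theta)$. It increases from $1/6$ on $[0,\pi/2]$, because the quotient of the derivatives of numerator and denominator is $\theta/(3\sin2\theta)$. Hence
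$$D''\text{ decreases from }12\text{ to }0\text{ on }[0,\pi/8],\text{ and is negative afterwards.}\tag{1}$$
Put $s_0=\tau(\pi/6)=\pi/6-\sqrt3/4=0.090586\ldots$. Then $D(s_0)=\pi/3$ and $D'(s_0)=1$.

**Definition.** A *cap* for $e$ is an arc with the same endpoints and with signed area $X+B$, where $B\ge0$. A number $w$ is *$(a,s)$-admissible* for $e$ if some cap, of length $\Lambda$, satisfies
$$\Lambda-2\sqrt{sB}\le aw.\tag{2}$$
For $w\ge0$, admissibility persists when $a$ or $s$ increases.

**Lemma 5.** *Let a closed curve of signed area $A\ge0$ consist of arcs $e$ with $(a,s_e)$-admissible numbers $w_e$, where $\sum s_e\le\pi$. Then*
$$\sum w_e\ge\frac2a\sqrt{\Big(\pi-\sum s_e\Big)A}.$$

*Proof.* The caps form a closed curve of signed area $A+\sum B_e$. The isoperimetric and Cauchy–Schwarz inequalities give
$$\sum\Lambda_e\ge2\sqrt{\pi\Big(A+\sum B_e\Big)}\ge2\sqrt{\Big(\pi-\sum s_e\Big)A}+\sum2\sqrt{s_eB_e}.\qquad\square$$

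Define
$$W(t)=\tfrac12+\sigma t+\tfrac{23}8t^2\quad(|t|\le s_0),\qquad \omega=W(-s_0)=0.47129\ldots$$
Extend $W$ by $W(t)=\omega$ for $t<-s_0$ and $W(t)=D(t)-\omega$ for $t>s_0$. For an arc with $c>0$ and $t=X/c^2$, set
$$w(e)=cW(t)+\tfrac12\big(\ell-cD(t)\big).$$
If $c=0$, set $w(e)=2\ell/3$ when $X>0$, and $w(e)=\ell/3$ otherwise.

**Lemma 6.** *We have $w(e)\ge0$ and $w(e)+w(\bar e)\le\ell$. The number $w(e)$ is admissible for each of the pairs*
$$(\sqrt3,s_0),\qquad(1.67371,\,0.12275),\qquad(1.77749,\,0.06956),\qquad(1/0.47,\,0).$$
*For the first pair, (2) can be made strict unless $e$ is a segment.*

*Proof.* If $c=0$, use $e$ as its own cap when $X>0$, and a constant path otherwise. If $c>0$, scale to $c=1$. By Dido's inequality it suffices to work with $W(t)$.

By (1), the quotient $(D(t)-1)/t^2$ decreases on $(0,s_0]$. Its value at $s_0$ is $5.7517\ldots>23/4$. Thus $W(t)+W(-t)\le D(t)$ for all $t$.

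For the last pair, use the chord as cap if $t\le0$, and the circular arc of area $t$ if $t>0$. This works because $W\ge\omega$ for $t\le0$, $W\ge\frac12>0.47\,\pi/3$ on $[0,s_0]$, and $W\ge D/2$ afterwards.

For the other pairs, let $k\in\{5,6,7\}$, $\psi=\pi/k$ and $\kappa=2\sin\psi$. Let $\xi$ be the root nearest 0 of the quadratic equation
$$\kappa W(\xi)=(\cos\psi+2\kappa\xi)W'(\xi).$$
Put $a=\kappa/W'(\xi)$, $B_0=\tau(\psi)-\xi$ and $s=\kappa^2B_0$. To six decimals:

| $k$ | $\xi$ | $a$ | $B_0$ | $s$ |
|---|---|---|---|---|
| 5 | 0.021744 | 1.673706 | 0.088817 | 0.122741 |
| 6 | 0 | $\sqrt3$ | $s_0$ | $s_0$ |
| 7 | −0.015505 | 1.777486 | 0.092373 | 0.069558 |

It suffices to prove $(a,s)$-admissibility for these three exact pairs.

*Case $|t|\le s_0$.* Put $y=t-\xi$ and $B=B_0-y/2$. The table gives $B\ge B_0/4$ and $\kappa/(9B_0)\le3/2$. Take the circular cap of area $t+B=\tau(\psi)+y/2$. Since $D''\le12$,
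$$\Lambda\le D(\tau(\psi))+\kappa y/2+\tfrac32y^2.$$
Also
$$2\sqrt{sB}=\kappa(B_0+B)-\frac{\kappa y^2}{4(\sqrt{B_0}+\sqrt B)^2}\ge2\kappa B_0-\kappa y/2-\tfrac32y^2 .$$
Now $D(\tau(\psi))-2\kappa\tau(\psi)=\cos\psi$ and $23a/8>4$. Therefore
$$\Lambda-2\sqrt{sB}\le\cos\psi+2\kappa\xi+\kappa y+3y^2=aW(\xi)+aW'(\xi)y+3y^2\le aW(t)-y^2.$$

*Case $t<-s_0$.* Keep the cap used at $-s_0$. Then $B$ increases, while $\Lambda$ and $W$ are unchanged.

*Case $t>s_0$.* Keep the value $B$ used at $s_0$, which is at most $0.055$, and take the circular cap of area $t+B$. On $[s_0,\pi/8]$ we have
$$D'(t+B)\le D'(t)+12B\le1.66\,D'(t).$$
Beyond $\pi/8$ we have $D'(t+B)\le D'(t)$. So $a(D(t)-\omega)-D(t+B)$ increases for $t\ge s_0$. Since $D(s_0)-\omega\ge W(s_0)$, the inequality follows from the one at $s_0$.

For $k=6$, the resulting inequality is strict whenever $t\ne0$. If $t=0$ and $e$ is not a segment, then $w(e)>W(0)$. $\square$

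**Lemma 7.** *Let a closed curve of signed area $A>0$ consist of $n$ arcs with weights $w(e)$, and any number of extra arcs with $(\sqrt3,0)$-admissible weights. The total weight $S$ satisfies $S\ge h_n\sqrt A$, where*
$$h_n=h+0.0309(6-n)\quad(n\le6),\qquad h_n=h-0.028(n-6)\quad(n\ge6).$$
*If there are no extra arcs, $0.0309$ may be replaced by $0.0386$, and equality holds only for a regular hexagon with $n=6$.*

*Proof.* Apply Lemma 5. Each function $\frac2a\sqrt{\pi-ns}$ is concave in $n$, so it suffices to check the endpoints of each range.

- The first pair gives $2.04665\ldots>h+6(0.0309)$ at $n=0$, and exactly $h$ at $n=6$.
- The second pair, used only without extra arcs, gives $2.117\ldots>h+6(0.0386)$ at $n=0$, and $1.89987\ldots>h+0.0386$ at $n=5$.
- The third pair gives $1.83327\ldots>h_7$ at $n=7$, and $1.708\ldots>h_{12}$ at $n=12$.
- The fourth pair gives $1.6661\ldots>h_n$ for $n\ge13$.

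Suppose equality holds and there are no extra arcs. Then $n=6$ and all arcs are segments, with caps of area $s_0c^2$. Equality in Lemma 5 makes the sides equal and the vertices concyclic. $\square$

## 3. Reduction to networks

Let $f\ge0$ be nondecreasing, with $f(A)/A$ nonincreasing and $f(A)\le h\sqrt A$. In particular, $f$ is subadditive.

A *network* is a finite graph with all vertices of degree three, of one of two kinds:

- connected, bridgeless and embedded in the plane;
- embedded in a flat torus, with faces that lift to Jordan domains.

On a torus, sides and incidences are counted in the lift. Let $L$ be the total length. Sums of $f(|F|)$ run over bounded faces. Euler's formula gives
$$\sum_{\text{all faces}}(6-\text{number of sides})=12\ \text{ in the plane},\qquad 0\ \text{ on a torus}.\tag{3}$$

Call a network *reduced* if it has the following two properties.

**(R1)** Every side of a bounded face $F$ has length at most $f(|F|)$.

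**(R2)** If a closed disc $U$ is a union of closed bounded faces, each with $f(|F|)<\sqrt{\pi|F|}$, then at least three edge-ends are attached to $U$ from outside.

**Proposition 8.** *Suppose $L\ge\sum f(|F|)$ for all reduced networks. Then every cluster and periodic tiling satisfies $\operatorname{Per}\ge\sum f(|E_k|)$. If a periodic tiling gives equality, its interfaces form a reduced network on the torus, and $L=\sum f(|F|)=\sum f(|E_k|)$.*

*Proof.* We first prove $L\ge\sum f(|F|)$ for all finite plane graphs with degrees at most three. Take a counterexample with the fewest edges and no isolated vertices.

It is connected. Indeed, each bounded face lies in a bounded face of the component carrying its outer boundary, this assignment is injective, and $f$ is nondecreasing. It has no bridge, since a bridge can be deleted. It is not a single loop, by the isoperimetric inequality. Vertices of degree two can be suppressed, so there are none. Thus it is a network.

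If (R1) fails, delete the offending edge. Then $\sum f$ drops by at most $f(|F|)$, and $L$ drops by more.

If (R2) fails, delete all edges in $U$, except that when two edge-ends are attached we keep the shorter arc of $\partial U$ between them. The disc is absorbed by one neighbouring face. The deleted length is at least
$$\tfrac12\sum_{F\subset U}P(F)\ge\sum_{F\subset U}\sqrt{\pi|F|}>\sum_{F\subset U}f(|F|).$$
Both deletions give smaller counterexamples. So the network is reduced, contrary to the hypothesis.

For any prescribed areas, a least-perimeter planar cluster exists and consists of finitely many circular arcs or segments meeting in threes [M]. Its cells are unions of bounded faces. Subadditivity of $f$ now proves the claim for clusters.

For a periodic tiling, put $\Omega=\bigcup E_k$ and apply the cluster inequality to an $R\times R$ block of periods. The union of the block has perimeter $o(R^2)$. This follows by dominated convergence from
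$$\sum_{g\ne0}\mathcal H^1\big(\partial^*\Omega\cap\partial^*(\Omega+g)\big)=P(\Omega)<\infty,$$
where $g$ runs over the lattice. Divide by $R^2$ and let $R\to\infty$.

A periodic tiling giving equality minimizes perimeter for its lattice and areas. By [NNP, Theorem 2.1], its cells are finite unions of bounded, simply connected curvilinear polygons meeting in threes. It therefore gives a network on the torus. Regarding its faces as cells, we obtain
$$L\ge\sum f(|F|)\ge\sum f(|E_k|)=L.$$
If (R1) or (R2) failed, we could perform the corresponding deletion along a sufficiently sparse sublattice. The faces of the resulting graph would violate the periodic inequality. $\square$

## 4. Proof of Theorem 1

Scale so that all areas lie in $[1,1.9]$, and take $f(A)=h\min\{A,\sqrt A,\sqrt{1.9}\}$.

In a reduced network, orient each face boundary with the face on its left. Let $S(F)$ be the sum of $w(e)$ over the sides of $F$. By Lemma 6, $L\ge\sum S(F)$. We claim that a bounded face with $n$ sides and area $A$ satisfies
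$$S(F)\ge f(A)+0.0386(6-n).\tag{4}$$

Put $y=\min\{\sqrt A,\sqrt{1.9}\}$. For $n\ge6$, Lemma 7 gives $S(F)\ge hy-0.028(n-6)y$. This implies (4), because $0.028\sqrt{1.9}<0.0386$.

For $n\le5$, put $\delta=0.0386(6-n)$. Lemma 7 gives $S(F)>(h+\delta)y$, which suffices when $y\ge1$. If $y<1$, then (R1) gives $2\sqrt\pi\,y\le5hy^2$, so $hy>0.7>\delta$. Hence
$$(h+\delta)y-f(A)-\delta=(1-y)(hy-\delta)>0.$$

This proves (4). By (3), the sum of $6-n$ over bounded faces is nonnegative. So $L\ge\sum f(|F|)$, and Proposition 8 applies.

Equality on a torus forces every face to be a regular hexagon of area at least 1. These hexagons meet edge to edge, and a cell of area at most 1.9 contains only one of them. $\square$

## 5. Proof of Theorem 2

Write $\mu=\mu(\lambda)=m\sqrt\lambda$. Then $m_1<m\le m_1+\frac h2\sqrt\lambda<1.694$, and $\mu<0.027$. Take
$$f(A)=\max\{h\min(A,1),\ \mu\min(A/\lambda,1)\},$$
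so that $f(1)=h$ and $f(\lambda)=\mu$. Fix a reduced network.

Call a face *small* if its area is at most $\frac12$, and *large* otherwise. The unbounded face counts as large. A small face has $f(A)\le m\sqrt A<\sqrt{\pi A}$, so by (R1) it has at least three sides. An edge between a small face and a large face is *mixed*.

For a large face, let $n$ be the number of sides shared with large faces. For a small face, let $i$ and $j$ be the numbers of sides shared with small and large faces respectively, and put
$$d=j+i/2-3.$$
A *bead* is a small face with $(i,j)=(0,3)$ and area at most $2\lambda$.

### 5.1. Counting

Let $\mathcal D=\sum_{\rm small}d$. Formula (3) becomes
$$\sum_{\rm large}(6-n)=2\mathcal D+12\ \text{ in the plane},\qquad 2\mathcal D\ \text{ on a torus}.\tag{5}$$

We claim that $\mathcal D\ge0$. A component $U$ of the union of the closed small faces is a compact surface, possibly with boundary. Let $V_r$ count its vertices incident to exactly $r$ small faces. Summing over the faces of $U$ gives $\sum j=V_1+V_2$ and $\sum i=V_2+3V_3$. Hence
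$$\chi(U)=V_3-\tfrac12\sum i+\#\{F\subset U\},\qquad \sum_{F\subset U}d=V_1-3\chi(U).$$
If $\chi(U)\le0$, the last expression is nonnegative. Otherwise $U$ is a disc, and (R2) gives $V_1\ge3$.

### 5.2. Mixed edges

Orient a mixed edge $e$ with the small face on its left. Give the small face the weight
$$v(e)=\ell-\sigma c\quad(X\ge0),\qquad v(e)=(1-\sigma)\ell\quad(X<0).$$
Thus $(1-\sigma)\ell\le v(e)\le\ell-\sigma c$.

Give the large face the remainder $\ell-v(e)$. This is $(\sqrt3,0)$-admissible for $\bar e$: use the chord as cap in the first case, and $\bar e$ itself in the second.

Put $s_1=\sqrt3/2-\pi/6$, and note that $\frac43(\pi-3s_1)=m_1^2$.

**Lemma 9.** *The number $v(e)-0.07(X-s_0c^2)^2/\ell^3$ is $(\sqrt3,s_1)$-admissible for $e$.*

*Proof.* Scale to $c=1$ and write $t=X$. Put $B_1=s_1/3$ and $t_1=s_0+B_1=\tau(\pi/3)$. Use the circular cap of area $\max(t,0)+B_1$, and let $Z=\sqrt3\,v(e)-\Lambda+2\sqrt{s_1B}$. For $t\ge0$,
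$$Z=\sqrt3\,(\ell-D(t))+g(t),\qquad g(t)=\sqrt3D(t)-D(t+B_1)-1+2\sigma s_1.$$
Direct substitution gives $g(s_0)=g'(s_0)=0$. There are three ranges.

- On $[0,t_1]$, (1) gives $g''\ge(\sqrt3-1)D''(t_1)>2$. Hence $Z\ge g(t)\ge(t-s_0)^2$.
- For $t\ge t_1$ we have $D'(t+B_1)\le2\sigma D'(t)$. Indeed $D'\le2$ everywhere, $D'\ge\sqrt3$ on $[t_1,\pi/8]$, and $D'$ decreases afterwards. So $g'\ge D'/2$, and $Z\ge B_1^2+\frac12(\ell-D(t_1))\ge0.008\,\ell$.
- For $t<0$ we have $Z\ge g(0)+(\sqrt3-1)(\ell-1)\ge0.008\,\ell$, since $g(0)\ge s_0^2$.

Finally, $\ell\ge1$ and $|t-s_0|\le\ell^2/(2\pi)+s_0\le\ell^2/4$. So $Z\ge0.128(t-s_0)^2/\ell^3$ in every case, and $0.128>0.07\sqrt3$. $\square$

### 5.3. Small faces other than beads

Give such a face the weight $v(e)$ on its mixed sides and $w(e)$ on its other sides. Call the total $S(F)$. We claim that
$$S(F)>f(A)-0.16\sqrt\lambda\,d.\tag{6}$$

Lemmas 5, 6 and 9 give $S(F)\ge K\sqrt A$, where
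$$K^2=\tfrac43(\pi-is_0-js_1)=m_1^2-\tfrac43s_1d+\tfrac43(s_1/2-s_0)\,i,$$
provided this quantity is positive. The coefficient of $i$ in the last expression is positive. All the weights are also $(1/(1-\sigma),0)$-admissible, so in every case $S(F)>1.49\sqrt A$.

If $(i,j)=(0,3)$, then $d=0$ and $2\lambda<A\le\frac12$. So $S(F)\ge m_1\sqrt A>f(A)$, as required.

Otherwise put $\delta=-0.16d$. We show that $S(F)>(m+\delta)\sqrt A$. For $d\ge3/2$ the bound $1.49$ suffices. In the remaining cases we use $i+j\ge3$ and $i\equiv2d\pmod 2$:

| $d$ | $-3/2$ | $-1$ | $-1/2$ | $0$ | $1/2$ | $1$ |
|---|---|---|---|---|---|---|
| least possible $i$ | 3 | 2 | 1 | 2 | 1 | 0 |
| $K$ exceeds | 1.956 | 1.868 | 1.776 | 1.741 | 1.642 | 1.537 |
| $1.694-0.16d$ | 1.934 | 1.854 | 1.774 | 1.694 | 1.614 | 1.534 |

If $A\ge\lambda$, it follows that
$$S(F)>(m+\delta)\sqrt\lambda+1.49(\sqrt A-\sqrt\lambda)\ge\max\{\mu,hA\}+\delta\sqrt\lambda,$$
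because $hA\le1.49\sqrt A$. This is (6).

If $y=\sqrt{A/\lambda}<1$, then
$$S(F)-f(A)-\delta\sqrt\lambda>\sqrt\lambda\,(1-y)(my-\delta).$$
This is positive when $\delta\le0$. When $\delta>0$, the face has at most five sides, and (R1) gives $my\ge2\sqrt\pi/5>0.24\ge\delta$. This proves (6).

### 5.4. Beads

Consider a bead of area $A$ and perimeter $P$. Let its vertices be $z_1,z_2,z_3$, and let the side opposite $z_k$ have chord $c_k$ and signed area $X_k$. By (R1), each side has length at most $\mu$.

Put $C=\sum c_k$, and let $\Delta$ be the signed area of the triangle of chords. Let $o=\sum c_kz_k/C$ be its incentre, and put $T=\sum|o-z_k|$. The three sides, closed up through $o$, bound sectors of signed areas
$$b_k=X_k+\Delta c_k/C,\qquad \sum b_k=A.$$
These formulas, and those below, also hold for collinear vertices, by continuity. Since $|\Delta|/C\le C/(12\sqrt3)\le0.15\mu$, we have
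$$|b_k|\le\mu^2/(2\pi)+0.15\mu^2\le\lambda.$$

Define $\phi(b)=\frac h6(\sqrt{1+6b}-1)$. We claim that
$$P-T+\sum_k\phi(b_k)\ge f(A),\tag{7}$$
with equality only for a Reuleaux triangle of area $\lambda$.

Put $\delta_k=c_k-C/3$, $Y_k=X_k-s_0c_k^2$ and $Q=\sum(Y_k^2+\mu^2\delta_k^2)$. We have $|o-z_1|^2=c_2c_3(1-2c_1/C)$, and cyclically. So Cauchy–Schwarz gives
$$T^2\le c_1c_2+c_2c_3+c_3c_1=C^2/3-\tfrac12\sum\delta_k^2 .$$
As $C\le3\mu$, this implies $T\le\sigma C-\sum\delta_k^2/(7\mu)$. Lemmas 5 and 9 give
$$P-\sigma C\ge\sum v(e)\ge m_1\sqrt A+0.07\mu^{-3}\sum Y_k^2.$$
Together these yield
$$P-T\ge m_1\sqrt A+0.07\mu^{-3}Q\ge m_1\sqrt A+4Q.$$

Each $b_k$ differs from the common value $s_0C^2/9+\Delta/3$ by at most $|Y_k|+\mu|\delta_k|$. Hence $\sum(b_k-A/3)^2\le2Q$. Since $\phi''\ge-3$ on $[-\lambda,\lambda]$,
$$\sum\phi(b_k)\ge3\phi(A/3)-3Q.$$
So the left side of (7) is at least $m_1\sqrt A+3\phi(A/3)+Q=\mu(A)+Q$.

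The function $\mu(\cdot)$ is increasing and strictly concave, and it vanishes at 0. For $A\le2\lambda$ we therefore have $\mu(A)\ge\mu(\lambda)\min(A/\lambda,1)=f(A)$, with equality only at $A=\lambda$. This proves (7). Equality also requires $Q=0$, and Dido's inequality then identifies the Reuleaux triangle.

### 5.5. Large faces

The third edge at each vertex of a bead separates two large faces. Prolong it by the segment to the bead's incentre, and discard the sides of the bead. Crossings created in this way do not matter, because Lemma 7 uses signed areas.

The boundary of a large face now consists of $n$ possibly prolonged arcs and some mixed edges. Weight the former by $w$ and the latter as in §5.2, and call the total $S(F)$.

The face has acquired at most $n$ sectors. Let their signed areas be $b_1,b_2,\dots$, with sum $b$. For a bounded face of original area $A$, the new boundary has signed area $A+b$. We claim that
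$$S(F)\ge f(A)+0.03(6-n)+\sum\phi(b_k).\tag{8}$$

Note that $\phi(b_k)\le hb_k/2\le\lambda$. For $n\ge70$, the right side of (8) is negative. Assume $n\le69$, so that $|b|<0.018$ and $h_n>0$. Lemma 7 gives $S(F)\ge h_n\sqrt{A+b}$. This bound is increasing and concave in $A$, while $f(A)=h\min(A,1)$. It therefore suffices to check $A=\frac12$ and $A=1$.

For $A=\frac12$,
$$h_n\sqrt{\tfrac12+b}-0.03(6-n)\ge h\sqrt{0.482}-0.18>h/2+0.018.$$

For $A=1$ and $n\ge7$, we have $\sqrt{1+b}\le1.009$. Hence
$$h_n\sqrt{1+b}-0.03(6-n)\ge h\sqrt{1+b}+0.0017\ge h+\tfrac h2b-b^2+0.0017>h+\sum\phi(b_k).$$

For $A=1$ and $n\le6$, pad the list of sectors with zeros to six entries. Since $0.0309\sqrt{1+b}>0.03$, Jensen's inequality gives
$$h_n\sqrt{1+b}-0.03(6-n)\ge h\sqrt{1+b}\ge\frac h6\sum_{k=1}^6\sqrt{1+6b_k}=h+\sum\phi(b_k).$$

This proves (8). Equality requires $A=1$, $n=6$, and six equal entries in the padded list.

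For the unbounded face, $S(F)\ge0$ shows that (8) holds with $-0.18$ in place of $f(A)$.

### 5.6. Summation

By construction,
$$L\ge\sum_{\text{non-beads}}S(F)+\sum_{\rm beads}(P-T).$$
Add (6), (7) and (8). The terms $\phi(b_k)$ cancel. In the plane, the term 12 in (5) contributes $0.36$, which covers the loss of $0.18$. Thus
$$L\ge\sum f(|F|)+(0.06-0.16\sqrt\lambda)\,\mathcal D\ge\sum f(|F|).$$
Proposition 8 gives the inequality of Theorem 2.

Suppose a periodic tiling gives equality. Since (6) is strict, all small faces are beads. By (7) they are Reuleaux triangles of area $\lambda$, with all $b_k=\lambda/3$. Each large face has area 1 and touches either no beads or six. By Lemma 7, its modified boundary is a regular hexagon.

Adjacent hexagons share vertices, so either every vertex of this honeycomb carries a bead or none does. Finally, $\sum f(|F|)=\sum f(|E_k|)$ and $\mu/\lambda>h$, so no cell of area 1 is a union of beads. Hence each cell is a single face. $\square$

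## 6. Sharpness and proof of Corollary 3

We use the following mixing construction. Fix periodic tilings $\mathbf T_1,\dots,\mathbf T_J$ with bounded cells, and positive rationals $\alpha_j$. Let $R$ be a large integer such that all $\alpha_jR^2$ are integers. Consider the list of cell areas in $\alpha_jR^2$ periods of $\mathbf T_j$, for all $j$.

Let $\Pi$ be a fixed parallelogram such that $R\Pi$ has the total area of this list. Let $\Omega_R$ have the same area and perimeter $O(R)$, and suppose it differs from $R\Pi$ only within bounded distance of $\partial(R\Pi)$. Then $\Omega_R$ can be partitioned into cells with exactly the listed areas and
$$\tfrac12\sum P(\text{cells})=R^2\sum\alpha_j\operatorname{Per}(\mathbf T_j)+O(R).\tag{9}$$

To see this, cut $R\Pi$ into $J$ strips of the appropriate areas. In the $j$th strip, keep the whole periods of $\mathbf T_j$ that lie in both the strip and $\Omega_R$. Only $O(R)$ cells are missing. The uncovered set has perimeter $O(R)$ and lies in $O(R)$ unit grid squares. Sweep through these squares one at a time with a vertical segment, cutting off the missing areas in turn. This adds length $O(R)$ and proves (9).

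Take $\Omega_R=R\Pi$ and repeat periodically. Mixing regular honeycombs shows that Theorem 1 is asymptotically sharp. Mixing $\mathbf H_\lambda$ and the unit honeycomb in the proportions $N_2/2$ and $N_1-N_2/2$ does the same for Theorem 2 when $N_2\le2N_1$.

*(a)* This follows by rescaling, with $\lambda=x/(1-x)$. Non-attainment follows from the equality cases of the two theorems.

*(b)* Given a modification of $\mathbf H_\lambda$ inside a ball, choose a block of periods containing every cell that meets the ball. The modified block generates a periodic tiling with the same areas. By Theorem 2, its perimeter has not decreased.

*(c)* These $(3;9)$ tilings have $x<0.07$ and perimeter $h+m_1\sqrt x$ [NNP, Theorem 3.5]. Let $\Omega_R$ be an $R\times R$ block of their periods. Refill it using rescaled copies of $\mathbf H_{x/(1-x)}$ and of the honeycomb. By (9), the length decreases by
$$hR^2\Big(1-\tfrac12\big(\sqrt{1-x}+\sqrt{1+x}\big)\Big)-O(R),$$
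which is positive for large $R$. $\square$

## 7. Proof of Theorem 4

We return to the notation preceding Theorem 4 and identify $\mathbb R^2$ with $\mathbb C$. A minimizer exists [NN, Theorem 3.2]. By [NNP, Theorems 2.4 and 2.6, Lemma A.4], it has one of the three forms recalled below.

We show that a minimizer of each type has perimeter at least the corresponding value $F_3$, $F_4$ or $F_6$, and that the smallest of these values is always attained.

Let $\gamma\in[\pi/3,\pi/2]$ be the angle between $u$ and $v$. After a reflection, $u\bar v=b+i$. We have $pq\sin\gamma=1$, $b\le\sigma$ and $p^2\le2\sigma$.

We use two standard properties of a reduced basis. First, $p$ and $q$ are the successive minima of $G$. Second, $u$, $v$ and $v-u$ are shortest in the three nonzero classes of $G/2G$.

### The transition points

Since $M(\beta)^2=p^2+q^2+2pq\cos(\beta-\gamma)$, we have $F_4(0)=p+q$ and
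$$M(\pi/2)+m_2\sqrt x\le F_4(x)\le p+q+m_2\sqrt x.\tag{10}$$
As a function of $\sqrt x$, $F_4$ has slopes between $2\sqrt{\rho(\pi/3)}>0$ and $m_2<m_1$. Hence $F_4$ and $F_3-F_4$ increase strictly to infinity.

The Fermat tripod of the triangle $0,u,v$ has length $T=M(2\pi/3)<p+q$. Its legs have lengths
$$(b+\sigma)/T,\qquad (p^2-b+\sigma)/T,\qquad (q^2-b+\sigma)/T.$$
The first, which we call $\ell_0$, is the shortest, so $\ell_0\le\sigma p$. Moreover
$$(p+q)^2-T^2=2\sqrt{1+b^2}+b-\sqrt3\le b+\sigma,$$
so $p+q-T\le\ell_0/2$. By (10), $x_1$ exists and
$$0<\sqrt{x_1}\le\frac{\ell_0}{2(m_1-m_2)}\le0.9\,\ell_0\le0.52\,p.\tag{11}$$

Using $p^2\ge2pq\cos\gamma$, we find
$$F_6^2-(q+1.61p)^2\ge pq\,(0.8\cos\gamma+2\sqrt3\sin\gamma-3.22)>0.$$
Also $F_6=|v-\sqrt3\,iu|$ and $M(\pi/2)=|v-iu|$, so $F_6-M(\pi/2)\le(\sqrt3-1)p$. By (10), $x_2$ exists and
$$x_1<0.294\,p^2\le x_2\le0.426\,p^2<\tfrac12.\tag{12}$$

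### Type (3;9)

Such a tiling comes from a lattice tiling by one equiangular hexagon, by inserting a Reuleaux triangle at one class of vertices. The triangle has area at least $x$, so it adds length at least $m_1\sqrt x$.

The three edges at a vertex of the hexagonal tiling form the Fermat tripod of a triangle $0,g,g'$, where $g,g'$ is a basis of $G$. The square of its length is
$$\tfrac12\big(|g|^2+|g'|^2+|g-g'|^2\big)+\sqrt3\ge T^2.$$
Thus $\operatorname{Per}\ge F_3(x)$.

For $x\le x_1$, start from the tripod of $0,u,v$. A Reuleaux triangle of area $x$ has circumradius $2\sqrt x/(\sqrt3m_1)$, which is less than $\ell_0$ by (11). So it fits, and $F_3(x)$ is attained.

### Type (4;8)

One cell $E_1$ is a curvilinear rectangle with arcs of radius $r$. Its vertices are $\pm z,\pm\bar z$, where
$$z=r\sin(\pi/6-\theta)+ir\sin\theta,\qquad 0<\theta\le\pi/12.$$
Put $\beta=\pi/3+2\theta$. The cell has area $r^2\rho(\beta)$ and perimeter $2\pi r/3$.

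Straight edges of lengths $\ell,\ell'$ join it to its translates by the basis vectors $g=2z+\ell e^{i\beta/2}$ and $g'=2\bar z+\ell'e^{-i\beta/2}$. Equivalently,
$$\begin{aligned}ge^{-i\beta/2}&=\ell+r(\sqrt3-\sin\beta)-ir\cos\beta,\\ g'e^{i\beta/2}&=\ell'+r(\sqrt3-\sin\beta)+ir\cos\beta.\end{aligned}\tag{13}$$

Let $\widetilde M(\alpha)=|ge^{-i\alpha/2}+g'e^{i\alpha/2}|$. This is the function $M$ formed with $g,g'$ in place of $u,v$. From (13),
$$\operatorname{Per}=\tfrac{2\pi}3r+\ell+\ell'=\widetilde M(\beta)+2r\rho(\beta),\qquad \widetilde M'(\beta)=-r\cos\beta.$$
So $\operatorname{Per}$ is a critical value of $\alpha\mapsto\widetilde M(\alpha)+2\sqrt{|E_1|\rho(\alpha)}$.

The angle between $g$ and $g'$ lies in $(0,\beta]$. This function is therefore concave on $[\pi/3,\pi/2]$, and the critical value is its maximum. Moreover $|g|^2+|g'|^2\ge p^2+q^2$ and $g\cdot g'=\sqrt{|g|^2|g'|^2-1}\ge b$. Hence $\widetilde M\ge M$ on this interval. Since $|E_1|\ge x$, we get $\operatorname{Per}\ge F_4(x)$.

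Conversely, let $0<x\le x_2$. The maximizer $\beta$ defining $F_4(x)$ is a critical point, with $\gamma\le\beta\le\pi/2$ and $\beta>\pi/3$. Put $r=\sqrt{x/\rho(\beta)}$ and define $z$ as above. Rotate so that $ue^{-i\beta/2}+ve^{i\beta/2}$ is real and positive.

The two summands have positive real parts. Since $M'(\beta)=-r\cos\beta$, their imaginary parts are $\mp r\cos\beta$. Thus (13) holds for $g=u$, $g'=v$ and some real $\ell,\ell'$. Both are positive provided
$$2|z|=r\sqrt{4-2\sqrt3\sin\beta}<p.$$
If $\beta\ge5\pi/12$, then $4|z|^2\le2.33\,x<p^2$ by (12). If $\beta<5\pi/12$, then $M(\beta)\ge q$ gives
$$2|z|\le r=\frac{pq\sin(\beta-\gamma)}{M(\beta)\cos\beta}<p\,\frac{\sin(\pi/12)}{\cos(5\pi/12)}=p.$$

The curvilinear rectangle lies in the disc of radius $|z|<p/2$. Together with the four half-edges ending at $\pm u/2$ and $\pm v/2$, it lies in the Voronoi cell of $G$ and meets its boundary only at those four points. So the translates form an embedded tiling, and $F_4(x)$ is attained.

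### Type (6;6)

The tiling consists of alternating strips of two centrally symmetric equiangular hexagons. Their side lengths are $a,a',y_k$ and their areas are $\frac{\sqrt3}2\big(aa'+y_k(a+a')\big)$, for $k=1,2$. After a rotation, a basis of $G$ is
$$g=ae^{i\pi/3}+a'e^{2\pi i/3},\qquad g'=y_1+y_2+ae^{i\pi/3}+a'e^{-i\pi/3}.\tag{14}$$
Then $\operatorname{Per}=y_1+y_2+2a+2a'=g'-\sqrt3\,ig$. Hence
$$\operatorname{Per}^2=3|g|^2+|g'|^2+2\sqrt3\ge F_6^2.$$

Conversely, let $x_2\le x\le\frac12$, and rotate so that $v-\sqrt3\,iu$ is real and positive. The angle between $v$ and $-iu$ is at most $\pi/6$, so $|\arg(-iu)|<\pi/6$. Therefore $(u,v)$ has the form (14), with $a,a'>0$ and a real value of $y_1+y_2$.

The two area expressions sum to the covolume 1, so we can choose $y_1,y_2$ to give areas $x$ and $1-x$. Both are positive, because $3aa'\le p^2$ and (12) give $\frac{\sqrt3}2aa'<0.289\,p^2<x$. So $F_6$ is attained.

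Finally, the strictly smallest of the three values is $F_3$ for $x<x_1$, $F_4$ for $x_1<x<x_2$, and $F_6$ for $x>x_2$. This proves the theorem. $\square$

## References

- [CM] M. Caroccia, F. Maggi, *A sharp quantitative version of Hales' isoperimetric honeycomb theorem*, arXiv:1410.6128.
- [FT] L. Fejes Tóth, *Regular Figures*, Pergamon, 1964.
- [FoT] M. A. Fortes, P. I. C. Teixeira, *Minimum perimeter partitions of the plane into equal numbers of regions of two different areas*, Eur. Phys. J. E 6 (2001), 133–137.
- [GJJF] F. Graner, Y. Jiang, E. Janiaud, C. Flament, *Equilibrium states and ground state of two-dimensional fluid foams*, Phys. Rev. E 63 (2001), 011402.
- [H] T. C. Hales, *The honeycomb conjecture*, Discrete Comput. Geom. 25 (2001), 1–22.
- [M] F. Morgan, *Soap bubbles in $\mathbb R^2$ and in surfaces*, Pacific J. Math. 165 (1994), 347–361.
- [NN] F. Nobili, M. Novaga, *Lattice tilings with minimal perimeter and unequal volumes*, arXiv:2406.12461.
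- [NNP] F. Nobili, M. Novaga, E. Paolini, *Periodic double tilings of the plane*, arXiv:2502.08396.
- [NNP2] F. Nobili, M. Novaga, E. Paolini, *Anisotropic isoperimetric double tilings of the plane*, arXiv:2607.10636.
- [TGF] P. I. C. Teixeira, F. Graner, M. A. Fortes, *Mixing and sorting of bidisperse two-dimensional bubbles*, Eur. Phys. J. E 9 (2002), 161–169.
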